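\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem*{Corollary*}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{setup}[proposition]{Set-up}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\diag}{\mathrm{diag}}

\title{Bianchi modular forms of level one over $\Q(\sqrt{-2})$}
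\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every cuspidal Bianchi newform over $\Q(\sqrt{-2})$ of level $1$ or $\sqrt{-2}$, and of any weight $k\geq 2$, is a base change from $\Q$. This determines the cuspidal cohomology of $\GL_2(\Z[\sqrt{-2}])$ in all weights and answers, for this group, a question of Finis--Grunewald--Tirao. The underlying result is a vanishing theorem for Siegel modular forms of genus two and non-cohomological weight $\Sym^j\otimes\det^2$. We prove it for all $j$ by reducing an interpolation problem in $\mathbb{P}^4$ modulo $2$.
\end{abstract}

\maketitle

\section{Introduction}

The dimension of a space of elliptic modular forms of weight at least two is given by the Riemann--Roch theorem. There is no comparable formula over an imaginary quadratic field, where cusp forms contribute to two consecutive degrees of cohomology and cancel in the Euler characteristic. Base change from $\Q$ gives a lower bound, and computations in level one show that this bound is usually attained. Finis--Grunewald--Tirao \cite[\S 1.2]{FGT} asked whether it is attained in \emph{every} weight for certain small fields. One of these is $\Q(\sqrt{-2})$, the field for which Calegari--Mazur \cite{CM} had observed the phenomenon numerically. In this paper we show that all forms of level one over this field are base changes. A form that is not a base change would lift to a holomorphic Siegel modular form, and we show that the space containing the lift is zero.

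Let $K=\Q(\sqrt{-2})$, let $O_K$ be its ring of integers, and let $\p=(\sqrt{-2})$. Let $\eta$ be the quadratic character attached to $K$. As a Dirichlet character modulo $8$, it equals $1$ on the classes $1,3$ and $-1$ on the classes $5,7$.

\begin{setup}\label{setup}
Let $\pi$ be a cuspidal automorphic representation of $\GL_2(\A_K)$ with trivial central character, satisfying the following hypotheses.
\begin{itemize}
\item[] (\textsc{weight}) The parameter of $\pi_\infty$ is $z\mapsto \diag\big((z/|z|)^{k-1},(z/|z|)^{1-k}\big)$ for an integer $k\geq 2$.
\item[] (\textsc{level}) The conductor of $\pi$ divides $\p$.
\end{itemize}
\end{setup}

Let $S_k(O_K)$ be the space of Bianchi cusp forms of weight $k$ and level one. Its dimension is the number of such $\pi$ of conductor one. By \cite{Ha}, it is isomorphic to $H^1_{\rm cusp}(\GL_2(O_K),E_{k-2})$, where $E_n=\Sym^n\C^2\otimes\overline{\Sym^n\C^2}$.

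\subsection{Siegel modular forms of weight $(j,2)$}
Write elements of $\Sp_4(\Z)$ as $\gamma=\left(\begin{smallmatrix}A&B\\ C&D\end{smallmatrix}\right)=(\gamma_{mn})$, and let $\Gamma(N)$ be the principal congruence subgroup of level $N$. We consider two subgroups of $\Gamma(2)$, each with a quadratic character:
\begin{align*}
J^+&=\{\gamma\in\Gamma(2): \diag(C)\equiv 0 \bmod 4\}, & \chi^+(\gamma)&=\eta(\det D),\\
J^-&=\{\gamma\in\Gamma(2): \gamma_{21}\equiv\gamma_{31}\equiv\gamma_{41}\equiv 0 \bmod 4\}, & \chi^-(\gamma)&=\eta(\gamma_{11}).
\end{align*}
A holomorphic Siegel modular form has \emph{weight $(j,l)$} if it transforms under $\Sym^j\otimes\det^l$. We write $M_{j,l}(J,\chi)$ for the space of such forms on $J$ with character $\chi$.

\subsection{Main results}

\begin{Theorem}\label{thm:bc}
Under Set-up \ref{setup}, the representation $\pi$ is the base change of an elliptic newform of weight $k$. If $k$ is even, this newform can be taken to have level $1$ or $2$. If $k$ is odd, then $\pi$ has conductor one, and the newform has level $8$ and character $\eta$.
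\end{Theorem}

\begin{Corollary*}
For every $k\geq 2$,
\[
\dim S_k(O_K)=\dim H^1_{\rm cusp}(\GL_2(O_K),E_{k-2})=
\begin{cases}\dim S_k(\SL_2(\Z)) & \text{if $k$ is even},\\ (k-3)/2 & \text{if $k$ is odd}.\end{cases}
\]
\end{Corollary*}

We deduce Theorem \ref{thm:bc} from the following statement.

\begin{Theorem}\label{thm:van}
We have $M_{j,2}(J^+,\chi^+)=0$ for every even $j\geq 0$, and $M_{j,2}(J^-,\chi^-)=0$ for every odd $j\geq 1$.
\end{Theorem}

\begin{remark}
The question in \cite{FGT} is stated for $\SL_2(O_K)$. The cohomology of this group with coefficients in $E_n$ is the sum of the cohomology of $\GL_2(O_K)$ with coefficients in $E_n$ and in $E_n\otimes\det$. We settle the question for the first summand, which consists of the everywhere unramified forms. The forms in the second summand are ramified at $\p$, and we do not treat them.
\end{remark}

\subsection{Comparison with earlier works}
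The computations of Calegari--Mazur \cite{CM}, Finis--Grunewald--Tirao \cite{FGT} and Rahm--\c{S}eng\"un \cite{RS} each concern finitely many weights. For general $k$, the published results are asymptotic upper bounds for the dimension. They are $O(k^2/\log k)$ in \cite{FGT}, then $O(k^{5/3+\epsilon})$ by Marshall \cite{Ma}, $O(k^{3/2+\epsilon})$ by Hu \cite{Hu}, and finally $O(k)$ by Fu \cite{Fu}. Fu's bound has the correct order of magnitude, but it does not exclude forms that are not base changes.

The passage from Bianchi forms to Siegel forms of weight $(j,2)$ is due to Harris--Soudry--Taylor \cite{HST}; see also \cite{BDPS,Mok}. Dimension formulas are not available in this weight. For $\Sp_4(\Z)$, Cl\'ery--van der Geer \cite{CG1}, with appendices by Chenevier, prove vanishing for $j\leq 52$.

The description of modular forms by polynomials in the six branch points of a curve of genus two goes back to Igusa \cite{Ig}. It was extended to vector-valued forms by Cl\'ery--Faber--van der Geer \cite{CFG}. Our Proposition \ref{prop:Phi} is a variant of one direction of the holomorphy criterion in level two of Cl\'ery--van der Geer \cite{CG2}. The polynomials so obtained have degree growing with $j$. We reduce them modulo $2$ and restrict them to a cuspidal rational curve through all their multiple points. What remains is a finite linear system that does not depend on $j$.

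\subsection{The role of the hypotheses in Set-up \ref{setup}}
The hypothesis (\textsc{level}), together with the fact that $K$ is ramified only at $2$, ensures that the Siegel form lives on an explicit cover of the configuration space of six points. Some restriction on the field is necessary: classes that are not base changes were found in \cite{FGT} over $\Q(\sqrt{-7})$ and $\Q(\sqrt{-11})$. The proof must also distinguish $K$ from $\Q(\sqrt2)$. Indeed, Theorem \ref{thm:van} becomes false if $\eta$ is replaced by the character of $\Q(\sqrt 2)$, as the theta series $\theta(Z)^3\theta(2Z)$ shows.

\tableofcontents

\section{Siegel modular forms and six points on a line}

Let $V$ (respectively $\Omega$) be the set of subsets of $\{1,\dots,6\}$ of even (respectively odd) cardinality, modulo taking complements. Then $V$ is a symplectic space over $\F_2$, whose $15$ non-zero elements are the pairs $\{m,n\}$. The set $\Omega$ is an affine space under $V$. It consists of six \emph{singletons} and ten \emph{triples}. We also regard $v\in\Omega$ as a point of $\Z^6$, namely the characteristic function of a singleton or triple representing it.

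Throughout, $\{i,i',i''\}=\{1,2,3\}$ and $\{r,r',r''\}=\{4,5,6\}$. The triples are $v_0=\{1,2,3\}$ and the nine elements $v_{i,r}=\{i',i'',r\}$. We write $[\,\cdot\,]$ for the indicator of a condition.

Let $\cU\subset\C^6$ be the set of points $a$ with distinct coordinates. Consider the curve $C_a: y^2=\prod_m(x-a_m)$, with differentials $\omega_1=x\,dx/y$ and $\omega_2=dx/y$. Fix a symplectic basis of the homology at a base point. For $\delta\in\Z^4$, let $T_\delta$ be the transvection $x\mapsto x+\langle x,\delta\rangle\delta$. We use the following classical facts \cite[Chapter IIIa]{Mu}.
\begin{itemize}
\item The monodromy of the family $C_a$ has image $\Gamma(2)$.
\item There is a symplectic isomorphism $V\cong\F_2^4$ for which every meridian of the hyperplane $a_m=a_n$ has monodromy $T_\delta^{\pm2}$ with $\delta\equiv\{m,n\}$. Changing the basis, we can make this any prescribed symplectic isomorphism.
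\end{itemize}

Let $F$ be a form of weight $(j,l)$ on a congruence subgroup. Let $Z$ be the period matrix of $C_a$, and let $\varpi_1,\varpi_2$ be the normalized differentials. Viewing $F(Z)$ as a binary form, we obtain an element
\[
F(Z)(\varpi_1,\varpi_2)\,(\varpi_1\wedge\varpi_2)^{l}\ \in\ \Sym^jH^0(C_a,\Omega^1)\otimes\det{}^lH^0(C_a,\Omega^1).
\]
Let $\Phi_F(a)$ be the coefficient of $\omega_1^j(\omega_1\wedge\omega_2)^l$ in this element. This is a holomorphic function on $\cU$ with finitely many branches. Continuation along a loop with monodromy $\gamma$ replaces it by $\Phi_{F|\gamma}$.

\begin{proposition}\label{prop:Phi}
Every branch of $\Phi_F$ has the following properties.
\begin{enumerate}
\item It is invariant under translation by $(1,\dots,1)\C$, homogeneous of degree $j+3l$, and non-zero if $F\neq0$.
\item It is bounded near any point at which exactly two coordinates agree.
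\item Let $v\in\Omega$, $b\in\cU$ and $a=v+\epsilon b$ with $\epsilon\to0^+$. If $v$ is a singleton, then $\Phi_F(a)=O(\epsilon^{j/2+2l})$. If $v$ is a triple, then $Z$ converges in the Siegel upper half space and $\Phi_F(a)=O(\epsilon^{j/2+l}\|F(Z)\|)$. For $j=0$, the last estimate gives the exact order of magnitude.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Translating $x$ adds a multiple of $\omega_2$ to $\omega_1$. Scaling $x$ by $t$ multiplies $\omega_1,\omega_2$ by $t^{-1},t^{-2}$. This gives the first two assertions. The number $\Phi_F(a)$ is the value at $x=\infty$ of a binary form on the $x$-line. A M\"obius transformation moves any point other than the $a_m$ to $\infty$. So if $\Phi_F=0$, then $F$ vanishes on an open set of period matrices, and $F=0$.

(2) The limit curve is irreducible with one node, and $\omega_1,\omega_2$ tend to a basis of sections of its dualizing sheaf. Choose a homology basis in which the vanishing cycle is an $A$-cycle. Then the $A$-periods of $\omega_1,\omega_2$ tend to an invertible matrix, and $\mathrm{Im}\,Z$ is bounded below \cite[Chapter III]{Fay}. Each branch of $\Phi_F$ is computed in this basis by some $F|\gamma$ with $\gamma\in\Sp_4(\Z)$. This form is bounded there by Koecher's principle.

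(3) Let $v=(0,0,0,0,0,1)$ and put $x=\epsilon\xi$. The curve tends to the smooth curve $y^2=-\prod_{m\leq5}(\xi-b_m)$, and $\epsilon^{1/2}\omega_1,\ \epsilon^{3/2}\omega_2$ tend to a basis of its differentials. The first estimate follows.

Let $v=(0,0,0,1,1,1)$. Put $x=\epsilon\xi$ near $0$ and $x=1+\epsilon\xi$ near $1$. The curve tends to the union of two elliptic curves. The differentials $\epsilon^{1/2}(\omega_1-\omega_2)$ and $\epsilon^{1/2}\omega_1$ each tend to a non-zero differential on one of them and to zero on the other. Their periods therefore tend to those of the product of the two curves. The remaining assertions follow.
\end{proof}

By an \emph{invariant polynomial} we mean a homogeneous, translation invariant element of $\C[a_1,\dots,a_6]$. If such a polynomial is $O(\epsilon^n)$ at $v+\epsilon b$ for all $b\in\cU$, then it vanishes to order at least $n$ at $v$.

\subsection{The polynomials attached to a form on $J^+$}

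\begin{proposition}\label{prop:even}
Suppose that $j$ is even and $M_{j,2}(J^+,\chi^+)\neq0$. Put
\[
n_v=j/2+5+5[v\text{ is a singleton}]+3[v=v_0].
\]
Then there are invariant polynomials $P_I$ of degree $j+15$, indexed by the ten triples and not all zero, with the following properties.
\begin{enumerate}
\item For each pair $\{m,n\}$, we have a relation $\sum\pm P_I=0$, the sum being over the four triples $I=\{m,n,*\}$.
\item $P_I$ vanishes to order at least $n_v+2[v=I]$ at each $v\in\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Thomae's formula \cite[IIIa, \S8]{Mu}, the ten even theta constants can be labelled $\theta_I$ so that $\Phi_{\theta_I^4}=\pm c\,\Delta_I$. Here $c\neq0$ is a constant, and $\Delta_I$ is the product of the Vandermonde determinants of $I$ and of its complement. We arrange that $\theta_{v_0}=\theta:=\theta[0;0]$. Two consequences are needed. First, Proposition \ref{prop:Phi}(3) gives $\theta_I(Z)=O(\epsilon)$ along $I+\epsilon b$. Secondly, consider the vanishing determinant with rows $\big(1,\,a_*,\,a_*^2,\,(a_*-a_m)(a_*-a_n)\big)$, for $*\neq m,n$. Expanding it along the last column gives Riemann's relation
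\begin{equation}\label{eq:riemann}
\textstyle\sum_{I=\{m,n,*\}}\pm\theta_I^4=0.
\end{equation}

For $e\in\F_2^2$ put $f_e(Z)=\theta[e;0](2Z)$ and $h_e=\theta f_e$. The $f_e$ are algebraically independent. If $\theta_I$ has characteristic $[e';e'']$, then $\theta_I^2=\mathcal{B}_I(f,f)$, where $\mathcal{B}_I$ is the symmetric bilinear form $\sum_e(-1)^{e\cdot e''}x_ey_{e+e'}$.

The function $h_0(2Z)$ is the theta series of $x^2+2y^2$. It has weight one, level $8$ and character $\eta$ \cite[Chapter 1]{AZ}. Hence $h_0|\gamma=\eta(\det D)h_0$ if $\gamma\in\Gamma(2)$ and $C\equiv0\bmod4$. Up to a constant, inversion acts on the $h_e$ by the Fourier transform on $\F_2^2$. Translation by a symmetric matrix $2S$, with $S$ integral, multiplies $h_e$ by $(-1)^{e\cdot\diag(S)}$. So $\left(\begin{smallmatrix}1&0\\2S&1\end{smallmatrix}\right)$ sends $h_e$ to $h_{e+\diag(S)}$. It follows that $h_0|\gamma=\chi^+(\gamma)h_0$ on all of $J^+$, which also shows that $\chi^+$ is a character. It follows too that the span of the $h_e$ is the representation $\mathrm{Ind}_{J^+}^{\Gamma(2)}\chi^+$.

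Let $0\neq F_0\in M_{j,2}(J^+,\chi^+)$. There is then a $\Gamma(2)$-equivariant map $h_e\mapsto F_e$ sending $h_0$ to $F_0$. Put $\mathbf{F}=(F_e)$ and
\[
H_I=\mathcal{B}_I(h,h)\,\mathcal{B}_I(h,\mathbf{F})=\theta^3\,\theta_I^2\,\mathcal{B}_I(f,\mathbf{F}).
\]
The form $\mathcal{B}_I(h,h)^2=\theta^4\theta_I^4$ is modular on $\Gamma(2)$. By algebraic independence, the quartic polynomial $\mathcal{B}_I(x,x)^2$ is invariant under the induced representation, and hence so is its polarization. Thus $H_I\in M_{j,5}(\Gamma(2))$. Polarizing \eqref{eq:riemann} in the same way shows that the $H_I$ satisfy the relations in (1). The $H_I$ are not all zero, because the four forms $\mathcal{B}_I(f,\mathbf{F})$ with $e'=0$ add up to $4f_0F_0$.

The functions $P_I=\Phi_{H_I}$ are single-valued. By Proposition \ref{prop:Phi}(1),(2) and the extension theorems of Riemann and Hartogs, they are invariant polynomials of degree $j+15$. Proposition \ref{prop:Phi}(3) and the factor $\theta^3\theta_I^2$ give (2).
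\end{proof}

\subsection{The polynomials attached to a form on $J^-$}

\begin{proposition}\label{prop:odd}
Suppose that $j$ is odd and $M_{j,2}(J^-,\chi^-)\neq0$. Put $N=(j+5)/2$ and
\[
n_{v_0}=N+1,\qquad n_{\{i\}}=N+4,\qquad n_{\{r\}}=N+3,\qquad n_{v_{i,r}}=N-[r=5].
\]
Then there are invariant polynomials $P_{\br}$ of degree $j+9$, indexed by $\br=(r_1,r_2,r_3)\in\{4,5,6\}^3$ and not all zero, with the following properties.
\begin{enumerate}
\item The sum of $P_{\br}$ over any one index, the other two being fixed, is zero.
\item $P_{\br}$ vanishes to order at least $n_v$ at each $v\in\Omega$, and to order at least $n_v+[r_{i'}=r]+[r_{i''}=r]$ at $v=v_{i,r}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $e_1,\dots,e_4$ be the standard basis of $\Z^4$, so that $\gamma_{11}=\langle\gamma e_1,e_3\rangle$. We arrange that $e_1\equiv\{5,6\}$ and $e_3\equiv\{4,5\}$. Put
\[
\Theta_{i,r}=(a_i-a_r)(a_{r'}-a_{r''})\quad(r'<r''),\qquad \lambda_i=\Theta_{i,6}/\Theta_{i,5}.
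\]
Then $\Theta_{i,4}=\Theta_{i,5}-\Theta_{i,6}$. The cross-ratios $\lambda_i$ are coordinates on the moduli space $\mathcal{M}_{0,6}$.

We first identify the cover $\cU'\to\cU$ defined by $J^-$. This group is the common kernel of the characters $\gamma\mapsto(-1)^{\langle\gamma e_1-e_1,c\rangle/2}$ of $\Gamma(2)$, where $c\in V$ is orthogonal to $e_1$. The pairs $c=\{i,4\}$ span this orthogonal. The corresponding character takes the value $(-1)^{\langle e_1,\delta\rangle\langle\delta,c\rangle}$ on $T_\delta^2$. This value is $-1$ exactly when $\delta\equiv\{i,5\},\{i,6\},\{4,5\}$ or $\{4,6\}$. Therefore $\cU'$ is obtained by adjoining $b_i=\sqrt{\lambda_i}$ for $i=1,2,3$.

We next identify $\chi^-$. Write $\eta=\eta_4\eta_8$, where $\eta_4$ and $\eta_8$ are attached to $\Q(\sqrt{-1})$ and $\Q(\sqrt2)$. Put $x=\langle e_1,\delta\rangle$ and $y=\langle\delta,e_3\rangle$, so that $(T_\delta^n)_{11}=1+nxy$. The character $\eta_4(\gamma_{11})$ is defined on all of $\Gamma(2)$. It equals $-1$ on $T_\delta^2$ exactly when $\delta\equiv\{i,5\}$ or $\{4,6\}$. So it is the monodromy of $\prod_i\Theta_{i,5}^{1/2}$.

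The character $\eta_8(\gamma_{11})$ of $J^-$ is trivial on $-1$. It therefore descends to the corresponding cover of $\mathcal{M}_{0,6}$, which is the complement in $\C^3$ of the hyperplanes $b_i=0$, $b_i=\pm1$ and $b_i=\pm b_{i'}$. It is determined by its values on their meridians.
\begin{itemize}
\item For $b_i=\pm b_{i'}$, the monodromy is $T_\delta^{\pm2}$ with $\delta\equiv\{i,i'\}$. Both $x$ and $y$ are even, so the value is $1$.
\item For $b_i=0$, the monodromy is $T_\delta^{\pm4}$ with $\delta\equiv\{i,6\}$. Here $y$ is even, so the value is $1$.
\item For $b_i=\pm1$, the monodromy is $T_\delta^{\pm2}$ with $\delta\equiv\{i,4\}$. Here $x$ is even and $y$ is odd, so the value is $(-1)^{x/2}$. Conjugation by $T_{e_3}^2\in\Gamma(2)$ changes $x$ by $2y$. Both values thus occur, and the two hyperplanes have opposite values.
\end{itemize}
After changing the signs of the $b_i$, this character is the monodromy of $\prod_i(1+b_i)^{1/2}$.

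Let $0\neq F\in M_{j,2}(J^-,\chi^-)$. We have shown that $W=\Phi_F\prod_i(1+b_i)^{1/2}\Theta_{i,5}^{1/2}$ is single-valued on $\cU'$. Put $(c_{i,4},c_{i,5},c_{i,6})=(b_i-1,\,1,\,-b_i)$ and
\[
P_{\br}=\mathrm{Tr}_{\cU'/\cU}\big(W\,c_{1,r_1}c_{2,r_2}c_{3,r_3}\big).
\]
These functions satisfy (1). They are not all zero, since the trace pairing is non-degenerate. Using $1-b_i^2=\Theta_{i,4}/\Theta_{i,5}$, we find
\begin{equation}\label{eq:bound}
|P_{\br}|\ \ll\ \max|\Phi_F|\cdot\prod_{i=1}^3\Big(\max_r|\Theta_{i,r}|\Big)^{1/4}\,|\Theta_{i,5}|^{-1/4}\,|\Theta_{i,r_i}|^{1/2},
\end{equation}
where the first maximum is over the branches. Near a general point of $a_m=a_n$, this is $O(|a_m-a_n|^{-3/4})$. So $P_{\br}$ has no poles, and it is an invariant polynomial of degree $j+9$.

Finally, consider the $i$-th factor of \eqref{eq:bound} along $v+\epsilon b$. If exactly three of the coordinates of $v$ with indices $i,4,5,6$ agree, then this factor has order $1/2$ in $\epsilon$. If all four agree, it has order $1$. Otherwise these indices split as $\{i,r\},\{r',r''\}$, and it has order $[r_i=r]-\frac12[r=5]$. Adding these orders to those in Proposition \ref{prop:Phi}(3) gives (2).
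\end{proof}

\section{Reduction modulo $2$}

Let $\F$ be an algebraic closure of the rational function field $\F_2(\alpha_1,\alpha_2,\beta_4,\beta_5)$. Put $\alpha_3=\alpha_1+\alpha_2$ and $\beta_6=\beta_4+\beta_5$. There is an injective $\F_2$-affine map $\Omega\to\F$, $v\mapsto u_v$, given by
\[
u_{v_0}=0,\qquad u_{\{i\}}=\alpha_i,\qquad u_{\{r\}}=\beta_r,\qquad u_{v_{i,r}}=\alpha_i+\beta_r.
\]
Let $T$ be a variable and put $w=1/T$. The ring
\[
\cA=\F[[w^4,w^6,w^7]]
\]
consists of the power series whose coefficients of $w,w^2,w^3,w^5,w^9$ vanish.

\begin{lemma}\label{lem:red}
Let $(P_\iota)$ be a finite family of invariant polynomials of degree $d$, not all zero, satisfying some linear relations with integer coefficients. Suppose that $P_\iota$ vanishes to order at least $n_v+e_{\iota,v}$ at each $v\in\Omega$, where $n_v,e_{\iota,v}\geq0$. Put $d'=8d-\sum_vn_v$ and $G=\prod_v(1+u_vw)^{n_v}$. Then there are $X_\iota\in\F[T]$, not all zero and satisfying the same relations, such that
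\[
\textstyle\prod_v(T+u_v)^{e_{\iota,v}}\ \text{ divides }X_\iota,\qquad w^{d'}G\,X_\iota\in\cA.
\]
\end{lemma}

\begin{proof}
The hypotheses are linear conditions, defined over $\Z$, on the coefficients of the $P_\iota$. We may therefore assume that these coefficients are coprime integers. The reductions $\bar P_\iota$ modulo $2$ are not all zero and satisfy the same conditions.

In $\F^6/(1,\dots,1)\F$, the set $\Omega$ is the set of $\F_2$-points of the affine hyperplane $\sum a_m=1$. Let $u_1,\dots,u_4$ stand for $\alpha_1,\alpha_2,\beta_4,\beta_5$. Choose coordinates $x_1,\dots,x_4$ on the hyperplane, over $\F_2$, so that $u_v=\sum_m x_m(v)u_m$. The restrictions $p_\iota\in\F_2[x_1,\dots,x_4]$ of the $\bar P_\iota$ have degree at most $d$ and are not all zero.

Recall that a Moore matrix $(y_m^{2^n})$ is invertible when the $y_m$ are linearly independent over $\F_2$. We may thus define linear combinations $x_m(T)$ of $T,T^2,T^4,T^8$ by
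\[
\textstyle\sum_{m}x_m(T)\,u_m^{2^n}=T^{2^n},\qquad n=0,1,2,3.
\]
The curve $x(T)$ passes through $v$ at $T=u_v$. The $x_m(T)$ are linearly independent over $\F_2$. So the equations $\sum_m x_m(T)^{2^{-n}}(u_m/T)=1$ show that the four algebraically independent elements $u_m/T$ are algebraic over $\F_2(x_1(T),\dots,x_4(T))$. Hence the $x_m(T)$ are algebraically independent over $\F_2$, and the polynomials $p_\iota(x(T))$ are not all zero.

Put $X_\iota=p_\iota(x(T))/\prod_v(T+u_v)^{n_v}$. This is a polynomial with the required divisibility. Since $w^8$ and the $w^8x_m(T)$ lie in $\cA$, so does $w^{8d}p_\iota(x(T))=w^{d'}GX_\iota$.
\end{proof}

Only the class of $G$ modulo $\cA^\times$ matters. The group $\cA^\times$ contains $(1+cw)^4$ for all $c$, and the square of every element of $1+w^2\F[[w]]$. It also contains $\prod(1+uw)$ when $u$ runs over an $\F_2$-subspace of $\F$ of dimension $3$ or $4$, because $\prod(T+u)$ is then an additive polynomial. Put
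\[
R(T)=\prod_i(T+\alpha_i)\prod_r(T+\beta_r)=T^6+s_2T^4+s_3T^3+s_4T^2+s_5T+s_6 .
\]
For the multiplicities $n_v$ of the previous section we obtain, modulo $\cA^\times$,
\begin{align}
d'&=7, & G&\equiv w^6R &&\text{in Proposition \ref{prop:even}},\label{eq:Geven}\\
d'&=13, & G&\equiv w^7(T+\beta_5)R &&\text{in Proposition \ref{prop:odd}}.\label{eq:Godd}
\end{align}
For \eqref{eq:Godd}, use the subspace spanned by $\alpha_1,\alpha_2,\beta_5$. In both cases the integer $j$ has disappeared.

\section{Proving the vanishing theorem}

\subsection{Proof of Theorem \ref{thm:van} for even $j$}
Suppose that $M_{j,2}(J^+,\chi^+)\neq0$. Proposition \ref{prop:even}, Lemma \ref{lem:red} and \eqref{eq:Geven} give polynomials $X_I$, not all zero, such that $w^{13}RX_I\in\cA$ and $X_I$ has a double zero at $u_I$. Their relations say that $\sum_Ix(I)X_I=0$ when $x$ is one of the functions $1+a_m+a_n$ on $\Omega$. These functions span all affine functions on $\Omega$. Therefore
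\begin{equation}\label{eq:rel}
\textstyle\sum_I x(u_I)X_I=0\qquad\text{for all }x(u)\in\langle1,u,u^2,u^4,u^8\rangle_\F .
\end{equation}

We have $s_3=\alpha_1\alpha_2\alpha_3+\beta_4\beta_5\beta_6\neq0$, and $R'=s_3(T^2+\nu)$ with $\nu=s_5/s_3$. As $R$ has simple roots, it is prime to $T^2+\nu$. For a triple $I$, the differences between $u_I$ and the six roots of $R$ have the form $y_1,y_2,y_1+y_2,y_3,y_4,y_3+y_4$ with the $y_m$ algebraically independent. The sum of their inverses is non-zero, so $R'(u_I)\neq0$. In particular $s_5=R'(0)\neq0$.

Let $c_I$ be the coefficient of $T^7$ in $X_I$. Since $w^{12}R^2\in\cA$, the condition $w^{13}RX_I\in\cA$ means that
\[
X_I=c_I\,TR+x_3T^3+x_1T+x_0,\qquad s_5x_3+s_3x_1+s_2x_0=0.
\]
Write $R+TR'=E(T^2)$, so that $E(y)=y^3+s_2y^2+s_4y+s_6$ and $E(\nu)\neq0$. The double zero at $u=u_I$ gives $x_0=c_Iu^2R'(u)$ and $x_1=x_3u^2+c_IE(u^2)$. Hence
\[
x_0=c_Is_3(u^4+\nu u^2),\qquad x_3=c_I\Big(\frac{E(u^2)}{u^2+\nu}+s_2u^2\Big)=c_I\Big(u^4+\nu u^2+\kappa+\frac{E(\nu)}{u^2+\nu}\Big),
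\]
with $\kappa$ independent of $I$. In particular the $c_I$ are not all zero. For $x$ as in \eqref{eq:rel}, we obtain
\begin{equation}\label{eq:three}
\sum_Ic_Ix(u_I)=\sum_Ic_Ix(u_I)(u_I^4+\nu u_I^2)=\sum_I\frac{c_Ix(u_I)}{u_I^2+\nu}=0 .
\end{equation}

Consider the non-zero rational function $\varphi=\sum_Ic_I/(T+u_I)=\sum_{n\geq0}M_nT^{-n-1}$, where $M_n=\sum_Ic_Iu_I^n$. The first two sums in \eqref{eq:three} give
\[
M_0=M_1=M_2=M_4=M_6=M_8=0,\qquad M_5=\nu M_3,\qquad M_{12}=\nu M_{10}.
\]
The third sum, with $x=u+\sqrt\nu$ and $x=1$, shows that $\varphi$ has a double zero at $\sqrt\nu$. The polynomial $L=\prod_{v\in\Omega}(T+u_v)$ is additive of degree $16$. Multiplying out, we find
\[
L\varphi=(T^2+\nu)(M_3T^{10}+M_{10}T^3)+(\text{a multiple of }T)+(\text{an even polynomial of degree}\leq8).
\]
This polynomial is divisible by $T^2+\nu$, so the multiple of $T$ is zero. It is also divisible by $R$, since $\varphi$ has no poles at the roots of $R$. Hence there is a non-zero $g=g_4T^4+\dots+g_0$ with
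\[
Rg\in\langle1,T^2,T^3,T^4,T^6,T^{10}\rangle_\F .
\]
The coefficients of $T^9,T^8,T^7$ give $g_3=0$, $g_2=s_2g_4$ and $g_1=s_3g_4$. The coefficient of $T^5$ is then $s_5g_4$, so $g=g_0$. The coefficient of $T$ is now $s_5g_0$, so $g=0$. This is a contradiction. \qed

\subsection{A system of forty equations}
For $S\subset\{1,2,3\}$ put $Q_S=\prod_{i\in S}Q_i$, where $Q_i=(T+\alpha_{i'})(T+\alpha_{i''})$. Let $S^c$ be the complement of $S$.

\begin{lemma}\label{lem:forty}
Let $g_S\in\F[T]$, for $S\subset\{1,2,3\}$, be polynomials such that
\begin{equation}\label{eq:system}
w^{20}(T+\beta_5)R\cdot Q_{S^c}\sum_{S'\subset S}Q_{S'}^2\,g_{S'}\in\cA\qquad\text{for all }S.
\end{equation}
Then all the $g_S$ vanish.
\end{lemma}

\begin{proof}
Induction on $|S|$ shows that $\deg g_S\leq7-2|S|$. So \eqref{eq:system} is a system of $8\cdot5=40$ linear equations in $8+18+12+2=40$ unknowns. Its determinant lies in $\F_2[\alpha_1,\alpha_2,\beta_4,\beta_5]$. It therefore suffices to find one specialization in which the system has only the zero solution.

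Let the $\alpha_i$ be the three elements $\zeta\in\F_4^\times$. Let the $\beta_r$ be the three elements $\beta\zeta$, with $\beta_5=\beta$, where $\tau:=\beta^3$ and $q:=1+\tau$ are non-zero. Then $R=(T^3+1)(T^3+\tau)$. Put
\[
h_S=(T+\beta)g_S,\qquad U_S=\sum_{S'\subset S}Q_{S'}^2h_{S'}.
\]
Thus $\deg U_S\leq8+2|S|$, and $\sum_{S'\subset S}U_{S'}=Q_S^2h_S$. Since $w^6Q_1Q_2Q_3=1+w^6$ lies in $\cA^\times$, condition \eqref{eq:system} says that the expansion $(T^3+1)U_S/Q_S=\sum_{n\leq11}z_nT^n$ satisfies
\begin{equation}\label{eq:z}
z_{10}=z_9=z_6=0,\qquad z_8=\tau z_{11},\qquad z_2=\tau z_5 .
\end{equation}
These conditions keep their form under a substitution $T=\zeta t$. If $\alpha_i=\zeta$, we write $U_\zeta$ for $U_{\{i\}}$ and $U^\zeta$ for $U_{\{i',i''\}}$, and we expand both in the variable $t=T/\zeta$. Every function on $\F_4^\times$ is uniquely of the form $c(\zeta)=c_0+c_1\zeta+c_2\zeta^2$.

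\emph{Step 1: $S=\emptyset$.} Here \eqref{eq:z} gives
\[
U_\emptyset=x_0+x_1T+x_4T^4+x_8(T^8+qT^5+\tau T^2).
\]

\emph{Step 2: $|S|=1$.} For $U_\zeta=\sum y_nt^n$, condition \eqref{eq:z} reads
\[
y_{10}=y_9=y_8,\qquad y_7=qy_8,\qquad y_6=y_5,\qquad y_1+y_2=\tau(y_4+y_5).
\]
We also have $U_\zeta\equiv U_\emptyset\bmod t^4+t^2+1$. Put $a(\zeta)=y_{10}$, $b(\zeta)=y_6$ and $x'=(x_1+x_4)/q$. Solving, we get
\begin{equation}\label{eq:Uzeta}
\begin{split}
U_\zeta={}&x_0+x_1\zeta t+x_4\zeta(t^2+1)+x'\zeta(t^4+t^2+1)+qx_8\zeta^2(t^3+t^2+t)\\
&+b(\zeta)(t^3+1)(t^3+t^2+t)+a(\zeta)(t^6+1)(t^4+t^3+t^2+qt).
\end{split}
\end{equation}

\emph{Step 3: $|S|=2$.} Write $U_\emptyset+\sum_{\zeta'\neq\zeta}U_{\zeta'}=\sum m_nt^n$, with $t=T/\zeta$. For any function $c$ we have $\sum_{\zeta'\neq\zeta}c(\zeta')(\zeta/\zeta')^n=c(\zeta)+c_n\zeta^n$, the index being read modulo $3$. Hence
\begin{align*}
m_{10}&=a_0+a_2\zeta^2, & m_6&=b_1\zeta+b_2\zeta^2,\\
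m_9&=a_1\zeta+a_2\zeta^2, & m_5&=b_0+b_1\zeta+qx_8\zeta^2,\\
m_8&=a_0+a_1\zeta+x_8\zeta^2, & m_4&=a_0+b_0+x_4\zeta+(a_2+b_2)\zeta^2,\\
m_7&=q(a_0+a_2\zeta^2), & m_3&=(a_1+b_1)\zeta+(a_2+b_2+qx_8)\zeta^2 .
\end{align*}
Now $U^\zeta=\sum m_nt^n+(t^2+1)(t^6+1)h^\zeta$, where $h^\zeta$ is a non-zero scalar multiple of $h_S$ and has degree at most $4$. Let $c(\zeta)$ be its coefficient of $t^4$. The first four conditions in \eqref{eq:z} give
\begin{equation}\label{eq:hzeta}
h^\zeta=c(\zeta)(t^4+t^3+t^2+qt)+m_{10}t^2+m_9t+(m_7+m_8+m_9+m_{10}).
\end{equation}
The fifth condition becomes $m_3+m_4+m_5+q(m_6+m_7+m_8)+\tau(m_9+m_{10})=0$. Taking the coefficients of $1,\zeta,\zeta^2$, we obtain
\begin{equation}\label{eq:abx}
a_0=0,\qquad x_4=qb_1,\qquad x_8=b_2+qa_2 .
\end{equation}
The coefficients of $t^{12},t^{11},t^9,t^8,t^5$ in $U^\zeta$ are, respectively,
\[
c(\zeta),\qquad c(\zeta),\qquad \tau c(\zeta),\qquad m_7+m_9+c(\zeta),\qquad m_5+c(\zeta).
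\]

\emph{Step 4: $|S|=3$.} We have $U_S=Y+(T^{12}+1)h_S$ with $\deg h_S\leq2$, where
\[
Y=U_\emptyset+\sum_\zeta(U_\zeta+U^\zeta)=\sum_n Y_nT^n .
\]
The previous steps give $Y_{12}=c_0$, $Y_{11}=c_2$, $Y_9=\tau c_0$ and $Y_8=Y_5=b_2+c_2$. Condition \eqref{eq:z} reads
\[
h_S=q^{-1}Y_{11}T^2+Y_{12},\qquad Y_9=0,\qquad Y_5+qY_8+\tau Y_{11}=0 .
\]
The last two equations give $c_0=0$ and $b_2=0$. Then $h_S(\beta)=0$ gives $c_2=0$.

\emph{Step 5: the remaining conditions at $T=\beta$.} At $t=\beta/\zeta$, both $t^3+t^2+t$ and $t^4+t^3+t^2+qt$ take the value $\ell=\tau+\beta^2\zeta+\beta\zeta^2$. Put $b'=b_1+qa_1$. By \eqref{eq:Uzeta} and \eqref{eq:abx}, the vanishing of $U_\zeta$ at $T=\beta$ says that
\[
x_0+(x_1+\tau x')\beta+(x_4+x')(\zeta+\beta^2\zeta^2)+q\,\ell\,(b_0+b'\zeta)=0 .
\]
The coefficients of $\zeta$ and $\zeta^2$ give $b_0=\beta b'$ and $x'=x_4$, that is, $x_1=\tau x_4$. Then $U_\emptyset(\beta)=0$ gives $x_0=0$. The constant coefficient above is now $q^2\beta b'$, so $b'=b_0=0$.

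Finally, we have $m_7+m_8+m_9+m_{10}=0$. By \eqref{eq:hzeta}, the vanishing of $h^\zeta$ at $T=\beta$ says that
\[
c_1(\beta+\tau\zeta+\beta^2\zeta^2)+a_2\beta^2+a_1\beta+a_2\beta\zeta=0 .
\]
The coefficients of $\zeta^2,\zeta,1$ give in turn $c_1=0$, $a_2=0$ and $a_1=0$. Then $b_1$, $x_4$, $x_1$ and $x_8$ vanish as well. So every $U_S$ is zero, and hence so is every $g_S$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:van} for odd $j$}
Suppose that $M_{j,2}(J^-,\chi^-)\neq0$. Put $e_{i,r}=\beta_r^2+\alpha_i\beta_r$, so that
\[
Q_i+e_{i,r}=(T+\alpha_{i'}+\beta_r)(T+\alpha_{i''}+\beta_r).
\]
Proposition \ref{prop:odd}, Lemma \ref{lem:red} and \eqref{eq:Godd} give polynomials $X_{\br}$, not all zero, whose sum over any one index vanishes, and such that
\begin{equation}\label{eq:X}
\textstyle\prod_i(Q_i+e_{i,r_i})\ \text{ divides }X_{\br},\qquad w^{20}(T+\beta_5)R\,X_{\br}\in\cA .
\end{equation}

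Fix $i$ and drop it from the notation. The three $e_r$ are distinct, non-zero, and have sum zero. So a triple $(X_4,X_5,X_6)$ with sum zero is uniquely of the form $X_r=e_r(x+e_ry)$. Write $\prod_r(Q+e_r)=Q^3+\sigma Q+\sigma'$. Then $Q+e_r$ divides $X_r$ for all $r$ if and only if $Q^3+\sigma Q+\sigma'$ divides $x+Qy$. The module of such pairs $(x,y)\in\F[T]^2$ has as a basis the columns of
\begin{equation}\label{eq:gauge}
\begin{pmatrix}Q&\sigma'\\1&Q^2+\sigma\end{pmatrix}=
\begin{pmatrix}1+\sigma'Q^{-3}&\sigma'Q^{-2}\\ \sigma Q^{-3}&1+\sigma Q^{-2}\end{pmatrix}
\begin{pmatrix}Q&0\\1&Q^2\end{pmatrix}.
\end{equation}
Now $w^8Q^4\in\cA^\times$, while $w^8Q$ and $w^8Q^2$ lie in the maximal ideal of $\cA$. So $Q^{-2}$ and $Q^{-3}$ lie in this maximal ideal, and the middle matrix in \eqref{eq:gauge} belongs to $\GL_2(\cA)$.

Use these coordinates in each of the three indices to view $(X_{\br})$ as an element of $(\F[T]^2)^{\otimes3}$. It lies in the tensor product of the three modules just described. Indeed, this can be checked at each point $T=\alpha_i+\beta_r$ separately, where it is the divisibility in \eqref{eq:X}. Let $(g_S)\neq0$ be its coordinates in the tensor product of the three bases, where $S$ is the set of factors in which the second column is taken. By \eqref{eq:gauge}, the second condition in \eqref{eq:X} also holds for the entries of
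\[
\Big(\bigotimes_{i=1}^3\begin{pmatrix}Q_i&0\\1&Q_i^2\end{pmatrix}\Big)(g_S).
\]
This is exactly \eqref{eq:system}, contradicting Lemma \ref{lem:forty}. \qed

\section{Proof of Theorem \ref{thm:bc}}

Let $\pi$ be as in Set-up \ref{setup}, and let $\pi^c$ be its Galois conjugate. By \cite{BCGNT}, $\pi$ is tempered. Since $K_\p/\Q_2$ is totally ramified, the parameter of $\pi_\p$ is the restriction of a parameter $\phi_0$ over $\Q_2$ with semisimplification $\mu\oplus\mu^{-1}$, where $\mu$ is unramified. Either $\mu$ is unitary, or $\mu^2=|\cdot|$ and $\phi_0$ is of Steinberg type. In the notation of \cite{RoS}, consider the principal series
\begin{equation}\label{eq:ps}
\eta\mu^2\times\eta\rtimes\mu^{-1}\quad(k\text{ even}),\qquad\qquad \eta\times\mu^2\rtimes\mu^{-1}\quad(k\text{ odd})
\end{equation}
of $\GSp_4(\Q_2)$. If $\mu$ is unitary, it is irreducible and we call it $\Pi_2$. Otherwise we let $\Pi_2$ be its subrepresentation of type Va (for even $k$) or IIIa (for odd $k$).

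\begin{proposition}\label{prop:lift}
Suppose that $\pi\not\cong\pi^c$. Then there is a discrete automorphic representation $\Pi$ of $\GSp_4(\A_\Q)$ that is unramified at all odd primes, has component $\Pi_2$ at $2$, and is the holomorphic limit of discrete series of weight $(k-2,2)$ at infinity.
\end{proposition}

\begin{proof}
For even $k$ this follows from \cite[Theorem 4.1]{BDPS}. The following argument, as in \cite{Mok}, applies to all $k$. The automorphic induction $\Sigma$ of $\pi$ to $\GL_4(\A_\Q)$ is cuspidal \cite{AC}. Up to finitely many Euler factors,
\[
L(s,\Sigma,\wedge^2\otimes\eta^k)=\zeta(s)\,L(s,\eta)\,L(s,\mathrm{As}(\pi)\otimes\eta^{k+1}).
\]
The Asai factor does not vanish at $s=1$ \cite{Sh}. So $\Sigma$ is of symplectic type with multiplier $\eta^k$.

For such a $\Sigma$, Arthur's multiplicity formula for $\GSp_4$ states that every restricted tensor product of members of the local $L$-packets attached to $(\Sigma_v,\eta_v^k)$ occurs in the discrete spectrum. See \cite{GT} and \cite[Theorem 2.9.3]{BCGP}. The weighted fundamental lemma on which this rests is proved in \cite{HD}.

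At odd primes the packet contains an unramified representation. At infinity, the parameter is the sum of two copies of the parameter of the discrete series of weight $k$, and the multiplier $\mathrm{sgn}^k$ is the determinant of each copy. Its packet contains the stated limit of discrete series \cite{Mok}. At $2$, the parameter is $\phi_0\oplus(\phi_0\otimes\eta)$ with multiplier $\eta^k$. These data determine a parameter for $\GSp_4$ up to conjugacy \cite[Lemma 6.1]{GaT}, and it is that of $\Pi_2$ by \cite[Table A.7]{RoS}.
\end{proof}

Let $(J,\chi)$ be $(J^+,\chi^+)$ if $k$ is even and $(J^-,\chi^-)$ if $k$ is odd. Let $J_2$ be the closure of $J$ in $\Sp_4(\Z_2)$. The character $\chi$ extends to $J_2$ by the same formula.

\begin{lemma}\label{lem:type}
The representation $\Pi_2$ contains a non-zero vector on which $J_2$ acts by $\chi$.
\end{lemma}

\begin{proof}
Let $\mathsf{B}$ be the Borel subgroup on which $C=0$ and $A$ is upper triangular, and let $\mathsf{N}^-$ be the opposite unipotent group. The group $J_2$ contains all elements of $\mathsf{B}\cap\Sp_4(\Z_2)$ that are congruent to $1$ modulo $2$. So the Iwahori factorization of the principal congruence subgroup gives $J_2=(J_2\cap\mathsf{B})(J_2\cap\mathsf{N}^-)$. The character $\chi$ is trivial on the second factor. On the first factor it agrees with the character from which \eqref{eq:ps} is induced.

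Evaluation at the identity is a non-zero linear form $\Lambda$ on $\Pi_2$, and it is an eigenvector for $\mathsf{B}$. Choose $\xi$ with $\Lambda(\xi)\neq0$. After translating $\xi$ by a suitable element of the diagonal torus, we may assume that $J_2\cap\mathsf{N}^-$ fixes it. Then $\xi'=\int_{J_2}\chi(g)\,g\xi\,dg$ satisfies $\Lambda(\xi')=\Lambda(\xi)$, and is the required vector.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bc} and of the Corollary]
Suppose that $\pi\not\cong\pi^c$, and let $\Pi$ be as in Proposition \ref{prop:lift}. Take a vector-valued automorphic form in $\Pi$ that is of lowest weight at infinity, spherical at odd primes, and as in Lemma \ref{lem:type} at $2$. By strong approximation, it is non-zero on $\GSp_4(\R)^+\cdot\diag(1,1,u,u)$ for some $u\in\Z_2^\times$. Conjugation by $\diag(1,1,u,u)$ preserves both $J_2$ and $\chi$. We therefore obtain a non-zero element of $M_{k-2,2}(J,\chi)$, contradicting Theorem \ref{thm:van}.

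Hence $\pi\cong\pi^c$. By \cite{La}, $\pi$ is the base change of a cuspidal representation $\pi_0$ of $\GL_2(\A_\Q)$, which is unique up to twist by $\eta$. Its component at infinity is the discrete series of weight $k$. Its central character is $1$ or $\eta$, hence $\eta^k$ by parity. It is unramified at odd primes.

At $2$, inertia acts on the parameter of $\pi_0$ through a sum of copies of $1$ and $\eta$. If $k$ is even, the action is scalar, so one of $\pi_0$ and $\pi_0\otimes\eta$ has level $1$ or $2$, according as $\pi$ has conductor $1$ or $\p$. If $k$ is odd, inertia acts by $1\oplus\eta$, and the monodromy operator must vanish. Then $\pi_0$ has level $8$ and $\pi$ has conductor one. This proves Theorem \ref{thm:bc}.

Conversely, a newform of level $1$, or of level $8$ and character $\eta$, has an everywhere unramified base change. This base change is cuspidal unless the newform has complex multiplication by $K$. For even $k$ we get $\dim S_k(O_K)=\dim S_k(\SL_2(\Z))$. For odd $k$, the space $S_k(\Gamma_0(8),\eta)$ is spanned by $k-2$ newforms. Exactly one of them has complex multiplication by $K$, and twisting by $\eta$ permutes the others in pairs. So $\dim S_k(O_K)=(k-3)/2$.
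\end{proof}

\end{document}
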